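\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\q}{\mathfrak q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\aug}{aug}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Selmer Ranks of Quadratic Twists of Arbitrary Abelian Varieties}
\author{Claude}
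\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$, with no assumption on its polarizations, endomorphisms or 2-torsion. We show that the set of 2-Selmer ranks of the quadratic twists of $A$ is a finite union of arithmetic progressions, with an explicit common difference dividing $2g$, from which boundedly many integers have been removed. Its least element is given by Tamagawa ratios up to a bounded error. Both bounds depend on $g$ alone. If $A$ is principally polarized and satisfies a mild condition, for instance $A(K)[2]\simeq\Z/2\Z$, then parity and Tamagawa ratios account for all but boundedly many of the integers that fail to occur.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$. Its 2-Selmer rank
$$d_2(A)=\dim_{\F}\Sel_2(A/K)-\dim_{\F}A(K)[2]$$
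is an upper bound for its Mordell--Weil rank. We ask which values $d_2(A^d)$ takes as $A^d$ runs over the quadratic twists of $A$.

\begin{definition}
Put $R(A)=\{d_2(A^d):d\in K^\times\}$. Let $N_r(A,X)$ be the number of quadratic extensions $K(\sqrt d)/K$ whose conductor has norm less than $X$ and for which $d_2(A^d)=r$.
\end{definition}

For elliptic curves without rational 2-torsion the question was taken up by Mazur and Rubin \cite{MR}. Klagsbrun \cite{Kl1} treated curves with $E(K)[2]\simeq\Z/2\Z$, where two obstructions appear. All twists may have Selmer ranks of the same parity, and all twists may have Selmer rank above a positive bound \cite{Kl2}. He proved that if $E$ has no cyclic 4-isogeny over $K$, then $N_r(E,X)\gg X/\log X$ whenever $r$ has a permitted parity and is at least the number of complex places of $K$. For many elliptic curves the distribution of $d_2(E^d)$ is also known, by work of Heath-Brown, Swinnerton-Dyer, Kane and Smith \cite{HB,SD,Kane,Sm2,Sm3}.

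In higher dimension, the results that produce a given Selmer rank impose conditions on $A[2]$. This is so for Yu's results on hyperelliptic Jacobians \cite{Yu}, and for the distribution theorems of Smith \cite{Sm2} and of Bartel, Frengley and Morgan \cite{BFM}. Closest to the present paper is the work of Kim and Yu \cite{KY}. They raise $d_2(A)$ by a prescribed amount when $A[2]$ is rational. They also do so when $A$ is principally polarized, $A(K)[2]\ne0$, and some element of odd order in $\Gal(K(A[2])/K)$ has a two-dimensional fixed space. For a general $A$ they obtain upper and lower bounds for the increase.

Our first theorem holds for every $A$. It involves an integer that is read off from the Galois action on $A[4]$. Put $L=K(A[2],\sqrt{-1})$ and $G=\Gal(L/K)$. For $\sigma\in G_L$ define $\delta_\sigma\in\End(A[2])$ by
$$\delta_\sigma(2P)=\sigma P-P\qquad(P\in A[4]),$$
and define $\delta_\sigma$ on $A^\vee[2]$ in the same way.

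\begin{definition}\label{defm}
Let $\cE$ be the algebra of endomorphisms of $A[2]\oplus A^\vee[2]$ that commute with $G$ and with every $\delta_\sigma$. Let $m(A)$ be the greatest common divisor of the following numbers: $2g$; the $\F$-dimensions of the $\cE$-submodules of $A[2]\oplus A^\vee[2]$; and the dimensions of the fixed spaces $A[2]^\tau$, for $\tau\in G$ of odd order.
\end{definition}

Throughout, $C(g)$ denotes a sufficiently large constant that depends on $g$ only. In particular it is independent of $K$ and of the bad primes of $A$.

\begin{theorem}\label{periodic}
Let $A$ be any abelian variety of dimension $g$ over a number field, and let $r_0\in R(A)$. Then $N_r(A,X)\gg X/\log X$ for every $r\ge r_0+C(g)$ with $r\equiv r_0\pmod{m(A)}$.
\end{theorem}

Thus $R(A)$ is a union of infinite arithmetic progressions of difference $m(A)$, with a set of size bounded in terms of $g$ removed. Moduli larger than $2$ are needed. If $\End_K(A)$ contains the ring of integers of a field of degree $g$ in which $2$ is inert, then $R(A)\subset g\Z$.

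The second theorem locates the beginning of $R(A)$. The Tamagawa ratio of a $K$-isogeny $\phi:A\to A'$ is the product of local terms
$$\cT(\phi)=\prod_v\frac{|A'(K_v)/\phi A(K_v)|}{|A(K_v)[\phi]|}.$$
Put
$$t(A)=\max_{\ker\phi\subset A[2]}\log_2\cT(\phi)\ \ge 0,\qquad t_{\min}(A)=\min_{d\in K^\times}t(A^d).$$

\begin{theorem}\label{minimum}
For every abelian variety $A$ of dimension $g$ over a number field,
$$t_{\min}(A)-6g\le\min R(A)\le t_{\min}(A)+C(g).$$
\end{theorem}

So, up to a bounded error, every lower bound valid for all twists comes from Tamagawa ratios, as it does in the examples of \cite{Kl2}.

For principally polarized $A$, Morgan \cite{Mor} expresses the parity of $d_2(A^d)-d_2(A)$ as a sum of local terms. For $\epsilon\in\{0,1\}$ let $t_\epsilon(A)$ be the least value of $t(A^d)$ among the twists with $d_2(A^d)\equiv\epsilon\pmod2$, and put $t_\epsilon(A)=\infty$ if there is no such twist. The next theorem extends the main results of \cite{Kl1} to all dimensions, apart from a window of bounded length.

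\begin{theorem}\label{twoobs}
Let $A$ be principally polarized with $m(A)=2$, and let $r\equiv\epsilon\pmod 2$. If $r<t_\epsilon(A)-6g$ then $r\notin R(A)$. If $r\ge t_\epsilon(A)+C(g)$ then $N_r(A,X)\gg X/\log X$.

A principally polarized $A$ has $m(A)=2$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\dim A(K)[2]$ is prime to $g$, for instance $A(K)[2]\simeq\Z/2\Z$;
\item at some prime not above $2$, $A$ has semistable reduction of toric rank one, and the order of the geometric component group is not divisible by $4$;
\item some element of odd order in $G$ has a two-dimensional fixed space on $A[2]$.
\end{enumerate}
\end{theorem}

Klagsbrun showed that the lower-bound obstruction cannot affect both $E$ and its 2-isogenous curve. This too persists in general.

\begin{theorem}\label{isogeny}
Every abelian variety $A$ over $K$ is $K$-isogenous to some $A'$ with $\min R(A')\le C(g)$.
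\end{theorem}

\begin{corollary}\label{rank}
Every abelian variety of dimension $g$ over a number field has $\gg X/\log X$ quadratic twists of Mordell--Weil rank at most $C(g)$.
\end{corollary}

These results have three limitations. In general we do not determine which classes modulo $m(A)$ meet $R(A)$. The constant $C(g)$ is not optimized, so for $g=1$ we do not recover the smallest ranks obtained in \cite{Kl1}. Finally, we do not show that any of the Selmer ranks we construct is a Mordell--Weil rank.

\subsection{Layout}
Section \ref{selmer} collects facts about local conditions and Tamagawa ratios. In Section \ref{split} we twist by primes that split in $L$ and describe the Selmer group by linear equations over $\F[G]$. Matrix descriptions of this type go back to Monsky's appendix to \cite{HB}, and Smith \cite{Sm1} developed them for general Galois modules. The diagonal coefficients are spins in the sense of \cite{FIMR}, which the Chebotarev theorem does not control.

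Section \ref{down} proves Theorems \ref{minimum} and \ref{isogeny} by a first moment argument, in the spirit of the moment calculations of \cite{Sm2}. Section \ref{up} contains the main construction. It arranges the primes so that all spins cancel, and so that the Selmer group grows by the kernel of a prescribed matrix together with a fixed summand. The remaining results are deduced in Section \ref{proofs}.

\section{The 2-Selmer Group}\label{selmer}

\subsection{Background}
Put $M=A[2]$. For a finite $\F[G_K]$-module $N$ write $N^*=\Hom(N,\F)$. The Weil pairing identifies $A^\vee[2]$ with $M^*$. Since $G_L$ fixes $\mu_4$, the operator $\delta_\sigma$ on $M^*$ is the transpose of $\delta_\sigma$ on $M$. The map $\sigma\mapsto\delta_\sigma$ is a homomorphism from $G_L$ to the additive group $\End(M)$.

Let $\chi_d:G_K\to\F$ be the character of $K(\sqrt d)$. We identify $A^d[2]$ with $M$. Twisting by $d$ replaces $\delta_\sigma$ by $\delta_\sigma+\chi_d(\sigma)$, so it changes none of $L$, $\cE$ and $m(A)$.

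Let $W_v(d)\subset H^1(K_v,M)$ be the Kummer image of $A^d(K_v)$. Then $\Sel_2(A^d/K)$ consists of the classes in $H^1(K,M)$ that lie in $W_v(d)$ at every place $v$.

\begin{lemma}\label{local}
Let $v\nmid2\infty$ be a place of good reduction for $A$.
\begin{enumerate}[(i)]
\item If $v(d)$ is even, then $W_v(d)$ is the unramified subgroup.
\item If $v(d)$ is odd and $v$ splits completely in $L$, then $W_v(d)$ consists of the homomorphisms $\sigma\mapsto\delta_\sigma x+\chi_d(\sigma)x$ with $x\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the twist has good reduction, and the statement is standard. In (ii) inertia acts on $A^d[2^\infty]$ through $\pm1$, nontrivially, so $A^d(K_v)[2^\infty]=M$. Hence $W_v(d)$ is the Kummer image of $M$. If $x=2P$, the image of $x$ is $\sigma\mapsto(-1)^{\chi_d(\sigma)}\sigma P-P=\delta_\sigma x+\chi_d(\sigma)x$.
\end{proof}

Fix a finite set $S$ of places of $K$ that contains the archimedean places, the places above $2$ and the bad places of $A$. Take it large enough that the ring $\cO_{L,S}$ of $S$-integers of $L$ is principal. For a finite $\F[G]$-module $N$, let $H(N)$ be the finite group of classes in $H^1(K,N)$ unramified outside $S$, and put
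$$H_S(N)=\bigoplus_{v\in S}H^1(K_v,N),\qquad W_S=\bigoplus_{v\in S}W_v(1)\subset H_S(M).$$
Write $\loc:H(N)\to H_S(N)$ for localization. We use global duality in the following form.

\begin{theorem}[Poitou--Tate, Greenberg--Wiles]\label{duality}
The subgroups $\loc H(N)$ and $\loc H(N^*)$ are exact annihilators under the sum of the local Tate pairings. If $Y=\bigoplus_{v\in S}Y_v\subset H_S(N)$, then
$$\frac{|\loc^{-1}(Y)|}{|\loc^{-1}(Y^\perp)|}=\frac{|N^G|}{|(N^*)^G|}\cdot\frac{|Y|}{\prod_{v\in S}|H^0(K_v,N)|}.$$
\end{theorem}

\begin{proof}
See \cite[Theorem I.4.10]{Mil} and \cite[Theorem 8.7.9]{NSW}.
\end{proof}

\begin{theorem}[Morgan]\label{parity}
Suppose that $A$ is principally polarized, that $d$ is a square at every place of $S$, and that every prime ramified in $K(\sqrt d)$ splits completely in $L$. Then $d_2(A^d)\equiv d_2(A)\pmod2$.
\end{theorem}

\begin{proof}
By \cite[Theorem 10.12]{Mor}, the difference is congruent to the sum of the dimensions of the cokernels of the local norm maps for $K(\sqrt d)/K$. Each ramified prime contributes $2g$, and the other places contribute $0$.
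\end{proof}

\subsection{Tamagawa ratios}
Let $N\subset M$ be a submodule and $\phi_N:A\to A/N$ the quotient map. The local Kummer image for $\phi_N$ is the kernel of $H^1(K_v,N)\to H^1(K_v,A)$, which is the preimage of $W_v(1)$. Let $W_S(N)\subset H_S(N)$ be the preimage of $W_S$. The factors of $\cT(\phi_N)$ outside $S$ equal $1$, so
\begin{equation}\label{tam}
\cT(\phi_N)=\frac{|W_S(N)|}{\prod_{v\in S}|H^0(K_v,N)|}.
\end{equation}
The following bound goes back to Cassels \cite{Cas}.

\begin{lemma}\label{lower}
We have $d_2(A)\ge t(A)-6g$.
\end{lemma}

\begin{proof}
By Theorem \ref{duality} and \eqref{tam}, the group $\loc^{-1}(W_S(N))$ has order at least $4^{-g}\cT(\phi_N)$. It maps to $\Sel_2(A/K)$ with kernel of order at most $|M/N|\le4^g$. Finally, $\dim A(K)[2]\le2g$.
\end{proof}

\begin{lemma}\label{stable}
There is an abelian variety $A'$, isogenous to $A$ over $K$, with $t(A')=0$.
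\end{lemma}

\begin{proof}
The ratio $\cT$ is multiplicative under composition. Let $\alpha:A\to A$ be an isogeny. Comparing Haar measures on $A(K_v)$ shows that its factor at $v$ is $|\det(\alpha\mid\mathrm{Lie}\,A)|_v^{-1}$. So $\cT(\alpha)=1$ by the product formula. Composing with a fixed isogeny $A'\to A$, we see that all isogenies $A\to A'$ have the same ratio.

Up to isomorphism there are finitely many $A'$ isogenous to $A$ \cite{Fal,Zar}. Choose one for which this ratio is largest. Every isogeny with source $A'$ then has ratio at most $1$.
\end{proof}

\section{Twisting by Split Primes}\label{split}

\subsection{Residue symbols}
Let $\Lambda=\F[G]$, with the involution $\tau^*=\tau^{-1}$ and the augmentation $\aug:\Lambda\to\F$. Put
$$V=\bigoplus_{w\mid S}L_w^\times/(L_w^\times)^2,$$
written additively. Let $(\ ,\ )_S:V\times V\to\F$ be the sum of the Hilbert symbols. Define
$$B(b,b')=\sum_{\tau\in G}(\tau b',b)_S\,\tau\in\Lambda.$$
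The map $B$ is biadditive, and $B(b,b')^*=B(b',b)$.

A \textbf{split prime element} is an element $\pi\in\cO_{L,S}$ generating a prime $\q$ whose restriction to $K$ splits completely in $L$. Let $b(\pi)$ be its image in $V$. For $\alpha$ a unit at $\q$, let $[\alpha/\pi]\in\F$ be the additive quadratic residue symbol. For split prime elements $\pi,\pi'$ over different primes of $K$, put
$$z(\pi,\pi')=\sum_{\tau\in G}[\tau\pi'/\pi]\,\tau,\qquad z(\pi,\pi)=\sum_{\tau\ne1}[\tau\pi/\pi]\,\tau.$$
We call $z(\pi,\pi)$ the \textbf{spin} of $\pi$. Any list of split prime elements is understood to lie over distinct primes of $K$.

\begin{lemma}\label{recip}
We have $z(\pi,\pi')+z(\pi',\pi)^*=B(b(\pi),b(\pi'))$, also when $\pi=\pi'$.
\end{lemma}

\begin{proof}
Compare the coefficients of $\tau$. Hilbert reciprocity for the pair $(\tau\pi',\pi)$ gives
$$[\tau\pi'/\pi]+[\tau^{-1}\pi/\pi']=(\tau b(\pi'),b(\pi))_S,$$
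unless $\pi=\pi'$ and $\tau=1$. In that case both coefficients vanish, because $(b,b)_S=(-1,b)_S$ and $-1$ is a square in $L$.
\end{proof}

Since $\cO_{L,S}$ is principal, no quadratic extension of $L$ is unramified everywhere and split above $S$. Hence $\cO_{L,S}^\times/(\cO_{L,S}^\times)^2$ injects into $V$. Moreover, the maximal abelian extension of $L$ of exponent $2$ unramified outside $S$ is generated by the square roots of the $S$-units. Let $\Gamma$ be its Galois group.

Reciprocity gives $[u/\pi]=(u,b(\pi))_S$ for every $S$-unit $u$. So there is a surjective linear map $V\to\Gamma$ that sends $b(\pi)$ to the Frobenius element of $\pi$. The homomorphism $\delta$ factors through $\Gamma$, and so does the restriction to $G_L$ of any $h\in H(M)$. We write $\delta_b$ and $h(b)$ for their values at the image of $b\in V$.

\subsection{Prescribing the symbols}
For $b\in V$, let $\cP_b$ be the set of primes of $L$ generated by a split prime element $\pi$ with $b(\pi)=b$. That generator is unique up to squares, so we identify the prime with $\pi$.

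\begin{lemma}\label{cheb}
The set $\cP_b$ has positive natural density. For fixed split prime elements $\pi_1,\dots,\pi_k$, the vector $(z(\pi_j,\pi))_j$ is equidistributed in $\Lambda^k$ as $\pi$ runs over $\cP_b$.
\end{lemma}

\begin{proof}
The vector records the quadratic characters of $\pi$ at the $k|G|$ distinct primes $\tau\pi_j$. As $\cO_{L,S}$ is principal, the quotient of $V\times\Lambda^k$ by the image of $\cO_{L,S}^\times$ is a quotient of a ray class group of $L$. The class of the prime $(\pi)$ in it is that of $(b(\pi),(z(\pi_j,\pi))_j)$.

Primes are equidistributed in this quotient, and those not lying over a completely split prime of $K$ have density zero. Since the $S$-units modulo squares inject into $V$, the set $\{b\}\times\Lambda^k$ injects into the quotient. Both assertions follow.
\end{proof}

We cannot choose the spins, but we can make them depend on $b$ alone. The proof is a form of the density argument of Khare, Larsen and Ramakrishna \cite{KLR}.

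\begin{lemma}\label{prescribe}
There is a function $s:V\to\Lambda$ with the following property. For any $b_1,\dots,b_n\in V$ and any $z_{ij}\in\Lambda$ $(i<j)$, there are split prime elements $\pi_1,\dots,\pi_n$ with
$$b(\pi_i)=b_i,\qquad z(\pi_i,\pi_i)=s(b_i),\qquad z(\pi_i,\pi_j)=z_{ij}\quad(i<j).$$
\end{lemma}

\begin{proof}
By taking limits along an ultrafilter, extend natural density to a finitely additive probability measure $\mu$ on all sets of primes of $L$. Choose $s(b)$ so that the set $\cQ_b$ of $\pi\in\cP_b$ with spin $s(b)$ has positive measure.

Let $\cQ\subset\cP_{b'}$ have positive measure and let $\lambda\in\Lambda$. We claim that
$$\mu\{\pi'\in\cQ:z(\pi,\pi')=\lambda\}>0$$
for all but finitely many $\pi\in\cP_b$. If not, then for every $k$ there are exceptions $\pi_1,\dots,\pi_k$ over distinct primes of $K$. Outside a null set, every $\pi'\in\cQ$ then satisfies $z(\pi_j,\pi')\ne\lambda$ for all $j$. Lemma \ref{cheb} gives $\mu(\cQ)\le(1-|\Lambda|^{-1})^k$, which is false for large $k$.

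By the claim we can choose $\pi_1\in\cQ_{b_1}$ so that, for every $j>1$, the part of $\cQ_{b_j}$ on which $z(\pi_1,\cdot)=z_{1j}$ has positive measure. Replace the $j$-th set by this part, choose $\pi_2$ in the second set in the same way, and continue.
\end{proof}

Fix such a function $s$. By Lemma \ref{recip}, $s(b)+s(b)^*=B(b,b)$.

\subsection{The Selmer group of the twist}
For an $\F[G]$-module $N$, Kummer theory identifies $V\otimes N$ with $\bigoplus_{w\mid S}H^1(L_w,N)$. Let $\cores:V\otimes N\to H_S(N)$ be corestriction. It satisfies $\cores(\tau b\otimes\tau x)=\cores(b\otimes x)$.

\begin{proposition}\label{system}
Let $\pi_1,\dots,\pi_n$ be split prime elements. Put $b_i=b(\pi_i)$ and $z_{ij}=z(\pi_i,\pi_j)$, and suppose that $\sum b_i=0$. Let $d=\prod_i\mathbf N_{L/K}\pi_i$. Then $d$ is a square at every place of $S$, and $K(\sqrt d)$ is ramified exactly at the primes below the $\pi_i$. The group $\Sel_2(A^d/K)$ is isomorphic to the space of $(h,x_1,\dots,x_n)\in H(M)\times M^n$ satisfying
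\begin{gather}
\loc h+\sum_i\cores(b_i\otimes x_i)\in W_S,\label{atS}\\
h(b_i)+\delta_{b_i}x_i+\sum_jz_{ij}x_j+\aug\Big(\sum_jz_{ij}\Big)x_i=0\qquad(1\le i\le n).\label{row}
\end{gather}
\end{proposition}

\begin{proof}
The product of the $\pi_i$ is a square at every place above $S$, which gives the statements about $d$. Let $v_i$ be the prime of $K$ below $\pi_i$, and identify $K_{v_i}$ with the completion of $L$ at $\pi_i$.

For $x\in M$ let $\gamma_j(x)\in H^1(K,M)$ be the corestriction of $\pi_j\otimes x\in H^1(L,M)$. Its restriction to $G_L$ is $\sum_\tau\tau\pi_j\otimes\tau x$. So $\gamma_j(x)$ is unramified outside $S\cup\{v_j\}$, and its value on a generator of tame inertia at $v_j$ is $x$. Every class unramified outside $S\cup\{v_1,\dots,v_n\}$ is therefore uniquely of the form
$$c=h+\sum_j\gamma_j(x_j),\qquad h\in H(M).$$
By Lemma \ref{local}(i), it remains to impose the local conditions at $S$ and at the $v_i$. The condition at $S$ is \eqref{atS}.

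Let $\varphi_i$ be a lift of Frobenius at $v_i$ that fixes $\sqrt{\pi_i}$. By Lemma \ref{local}(ii), the condition at $v_i$ is $c(\varphi_i)=\delta_{b_i}x_i+\chi_d(\varphi_i)x_i$. We have
$$c(\varphi_i)=h(b_i)+\sum_jz_{ij}x_j,\qquad\chi_d(\varphi_i)=\sum_j\aug(z_{ij}),$$
so this condition is \eqref{row}.
\end{proof}

\section{Twisting to Lower the Selmer Rank}\label{down}

\begin{proposition}\label{small}
There is a $d$ as in Proposition \ref{system} with $d_2(A^d)\le t(A)+C(g)$.
\end{proposition}

\begin{proof}
The orders of $G$ and $M$ are bounded in terms of $g$. So are the number of submodules of $M$, and the orders of the groups $H^1(G,N)$ for $N$ a subquotient of $M$ or $M^*$.

Choose $b_1,\dots,b_n\in V$ and $z_{ij}\in\Lambda$ $(i<j)$ independently and uniformly at random. Put $z_{ii}=s(b_i)$ and $z_{ji}=z_{ij}^*+B(b_j,b_i)$. Let $\Sigma$ be the set of $(h,x)\in H(M)\times M^n$ that satisfy \eqref{atS} and
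\begin{equation}\label{row2}
h(b_i)+\delta_{b_i}x_i+\sum_{j\le n}z_{ij}x_j=0\qquad(1\le i\le n).
\end{equation}

By Lemmas \ref{recip} and \ref{prescribe}, every outcome is realized by split prime elements $\pi_1,\dots,\pi_n$. By Lemma \ref{cheb} we can add $\pi_{n+1}$ with
$$b(\pi_{n+1})=\sum_{i\le n}b_i,\qquad z(\pi_i,\pi_{n+1})=\sum_{j\le n}z_{ij}.$$
The augmentation terms then vanish in the first $n$ equations \eqref{row}. The solutions with $x_{n+1}=0$ lie in $\Sigma$, so the resulting twist has $|\Sel_2(A^d/K)|\le4^g|\Sigma|$. It suffices to show that the expected value of $|\Sigma|$ is $O_g(2^{t(A)})$ when $n$ is large.

Fix $(h,x)$, and let $N$ be the submodule of $M$ generated by the $x_i$. Choose a set $J$ of at most $2g$ indices such that the $x_j$ with $j\in J$ generate $N$. Condition on all the $b_i$. The sums $\sum_{j\in J}z_{ij}x_j$ for $i\notin J$ are independent and uniform in $N$. They are also independent of the $z_{ij}$ with $i,j\notin J$. Hence \eqref{row2} holds with conditional probability at most $|N|^{2g-n}$, and it can hold only if
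\begin{equation}\label{inN}
h(b_i)+\delta_{b_i}x_i\in N\qquad(1\le i\le n).
\end{equation}
We now sum over the pairs $(h,x)$ that give a fixed $N$.

\emph{Classes with $h(G_L)\not\subset N$.} Consider the $y\in N$ for which the linear map $V\to M/N$, $b\mapsto h(b)+\delta_by$, is zero. They form an affine subspace of $N$, possibly empty, that does not contain $0$. So they make up at most half of $N$. For any other $y$ the map vanishes on at most half of $V$. The probability of \eqref{inN}, averaged over $x\in N^n$, is therefore at most $(3/4)^n$. These classes contribute at most $|H(M)|\,|N|^{2g}(3/4)^n$, which tends to $0$.

\emph{Classes with $h(G_L)\subset N$.} The element $\sum_i\cores(b_i\otimes x_i)$ of $H_S(N)$ is uniform in $U=\cores(V\otimes N)$, because the $x_i$ generate $N$. So these classes contribute at most $|N|^{2g}/|U|$ times the order of the group of pairs $(h,u)$ with $h(G_L)\subset N$, $u\in U$ and $\loc h+u\in W_S$.

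The image of $H(N)$ has index at most $|H^1(G,M/N)|$ in the group of $h$ with $h(G_L)\subset N$. Putting $Y=\loc H(N)+U\subset H_S(N)$, we find that the contribution is
\begin{equation}\label{contrib}
\ll_g\frac{|\{(h,u)\in H(N)\times U:\loc h+u\in W_S(N)\}|}{|U|}\le\frac{|H(N)|\,|W_S(N)|}{|Y|}.
\end{equation}

By Theorem \ref{duality}, every element of $Y^\perp$ is the localization of some $h^*\in H(N^*)$. Corestriction is adjoint to restriction, so orthogonality to $U$ means that $h^*$ vanishes over $L_w$ for every $w$ above $S$. Since $\cO_{L,S}$ is principal, $h^*$ then vanishes on $G_L$ and comes from $H^1(G,N^*)$. Thus $|Y|\gg_g|H_S(N)|$.

For the same reason, the kernel of $\loc$ on $H(N^*)$ has order $O_g(1)$. The formula in Theorem \ref{duality}, applied to the whole of $H_S(N)$, now gives
$$|H(N)|\ll_g\frac{|H_S(N)|}{\prod_{v\in S}|H^0(K_v,N)|}.$$
By \eqref{tam}, the right side of \eqref{contrib} is $\ll_g\cT(\phi_N)\le2^{t(A)}$. Summing over $N$ completes the proof.
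\end{proof}

\begin{proof}[Proofs of Theorems \ref{minimum} and \ref{isogeny}]
The lower bound in Theorem \ref{minimum} is Lemma \ref{lower}, applied to each twist. For the upper bound, apply Proposition \ref{small} to a twist at which $t$ is least. For Theorem \ref{isogeny}, apply it to the variety of Lemma \ref{stable}.
\end{proof}

\section{Twisting to Raise the Selmer Rank}\label{up}

\begin{definition}
An \textbf{operator matrix} is a matrix whose entries are formal sums $\lambda+\delta_\sigma$, with $\lambda\in\Lambda$ and $\sigma\in G_L$. Its adjoint is obtained by transposing and replacing each entry by $\lambda^*+\delta_\sigma$. A square operator matrix is \textbf{admissible} if it equals its adjoint and has zero diagonal. If $T$ is admissible of size $\nu$, let $\kappa(T)$ be the dimension of the kernel of $T$ on $M^\nu$.
\end{definition}

Put
$$\iota=\dim M^G+\dim\Big\{(x_\tau)_{\tau\in G}:x_\tau\in M,\ \sum_\tau(\tau^{-1}+1)x_\tau=0\Big\}.$$

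\begin{proposition}\label{raise}
Let $T$ be admissible and let $r=d_2(A)+\kappa(T)+\iota$. Then $N_r(A,X)\gg X/\log X$.
\end{proposition}

The construction uses three devices. Two primes with the same spin together behave like one prime of spin zero. Four primes with the same class in $V$ introduce an operator $\delta_\sigma$ without disturbing the conditions at $S$. Finally, the ramification at the last prime is forced into $M^G$, where the spin of that prime has no effect.

\begin{proof}
Write $T_{kl}=\lambda_{kl}+\delta_{\sigma_{kl}}$. Let $a$ run over the pairs $(k,l)$ with $k<l$, in some fixed order. For each $a$ choose $b_a\in V$ with $\delta_{b_a}=\delta_{\sigma_{kl}}$.

\emph{Step 1: the symbols.} Let $D$ be the $\F$-vector space with basis
\begin{equation}\label{basis}
y_k\ \ (1\le k\le\nu),\qquad v_\tau\ \ (\tau\in G),\qquad u_{a,j},\ w_{a,j}\ \ (j=(j_1,j_2)\in\F^2),\qquad f,\ f'.
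\end{equation}
Define linear maps $\beta:D\to V$ and $c:D\to\Lambda$ by $\beta(u_{a,j})=b_a$ and $c(v_\tau)=\tau+1$, both being zero on the remaining basis vectors. Put $s_{aa}=s(b_a)$, and for $a<a'$ put $s_{aa'}=0$ and $s_{a'a}=B(b_{a'},b_a)$.

Define an $\F$-bilinear map $Z:D\times D\to\Lambda$ by the following values, where $a=(k,l)$ in the second and third lines:
\begin{align*}
&Z(y_k,y_l)=\lambda_{kl},&&Z(u_{a,j},u_{a',j'})=s_{aa'},\\
&Z(w_{a,j},y_k)=Z(y_k,w_{a,j})=j_1,&&Z(w_{a,j},y_l)=Z(y_l,w_{a,j})=j_2,\\
&Z(w_{a,j},u_{a,j})=Z(u_{a,j},w_{a,j})=1,\\
&Z(f,f)=Z(f',f')=s(0),&&Z(f,f')=Z(f',f)=s(0)+1.
\end{align*}
All other pairs of basis vectors have value $0$. Checking on the basis gives
\begin{equation}\label{Zrec}
Z(e,e')+Z(e',e)^*=B(\beta(e),\beta(e'))\qquad(e,e'\in D).
\end{equation}

Let $(e_i)_{i\in I}$ be the basis obtained from \eqref{basis} by adding $f$ to each $y_k$, each $v_\tau$ and each $w_{a,j}$. Then $Z(e_i,e_i)=s(\beta(e_i))$ for every $i$. By \eqref{Zrec} and Lemmas \ref{recip} and \ref{prescribe}, there are split prime elements $\pi_i$ with
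$$b_i:=b(\pi_i)=\beta(e_i),\qquad z(\pi_i,\pi_{i'})=Z(e_i,e_{i'})\qquad(i,i'\in I).$$
Fix them, and put $\mathbf e=\sum_ie_i$. Each $b_a$ occurs four times, so $\beta(\mathbf e)=0$.

Let $\pi_0$ be any further split prime element with
\begin{equation}\label{last}
b(\pi_0)=0,\qquad z(\pi_i,\pi_0)=Z(e_i,\mathbf e)+c(e_i)\quad(i\in I).
\end{equation}
Its spin is arbitrary. Let $d$ be the product of the norms of $\pi_0$ and the $\pi_i$. By Lemma \ref{cheb}, the primes satisfying \eqref{last} have positive density, so we obtain $\gg X/\log X$ fields $K(\sqrt d)$ with conductor of norm less than $X$. We show that $d_2(A^d)=r$ for all of them.

\emph{Step 2: the equations.} Apply Proposition \ref{system} with index set $I\cup\{0\}$. By \eqref{last}, row $i\in I$ of the matrix $(z_{ii'})$ has sum $c(e_i)$, whose augmentation is zero. By Lemma \ref{recip} and \eqref{Zrec} we have $z_{0i}=Z(\mathbf e,e_i)+c(e_i)^*$. So column $i\in I$ has sum $c(e_i)^*$.

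Write $x_i=\xi_i+x_0$ for $i\in I$, and put $\xi=\sum_ie_i\otimes\xi_i\in D\otimes M$. Set $Z(e,\xi)=\sum_iZ(e,e_i)\xi_i$. For $i\in I$, equation \eqref{row} becomes
\begin{equation}\label{rowi}
h(b_i)+\delta_{b_i}x_i+Z(e_i,\xi)+c(e_i)x_0=0.
\end{equation}
We replace the equation with index $0$ by the sum of all the equations. That sum is
\begin{equation}\label{sumrow}
\sum_{i\in I}\delta_{b_i}x_i+\sum_{i\in I}c(e_i)^*\xi_i+\theta x_0=0,
\qquad\theta=\sum_{i,i'\in I\cup\{0\}}\big(z_{ii'}+\aug(z_{ii'})\big).
\end{equation}
The spin of $\pi_0$ appears only in $\theta$, and $\aug(\theta)=0$.

\emph{Step 3: the solutions.} For a vector $e$ in the basis \eqref{basis}, let $\xi[e]\in M$ be the coefficient of $e$ in $\xi$. When $e_i=u_{a,j}$ we have $\xi_i=\xi[u_{a,j}]$. For the other indices $b_i=0$, and \eqref{rowi} is linear in $e_i$. Those equations are therefore equivalent to $Z(e,\xi)+c(e)x_0=0$ for $e=f,f',v_\tau,w_{a,j},y_k$. We take all the equations in turn.

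The square of the matrix $\left(\begin{smallmatrix}s(0)&s(0)+1\\s(0)+1&s(0)\end{smallmatrix}\right)$ is the identity. So the equations for $f$ and $f'$ say that $\xi[f]=\xi[f']=0$.

The equations for the $v_\tau$ say that $x_0\in M^G$. It follows that $\theta x_0=0$.

For $a=(k,l)$, the equation for $w_{a,j}$ says that
$$\xi[u_{a,j}]=j_1\xi[y_k]+j_2\xi[y_l].$$
In particular $\sum_j\xi[u_{a,j}]=0$, and the four $x_i$ belonging to $a$ add up to $0$. Hence $\sum_ib_i\otimes x_i=0$ and $\sum_i\delta_{b_i}x_i=0$. Condition \eqref{atS} now says that $h\in\Sel_2(A/K)$, and \eqref{sumrow} says that
$$\sum_\tau(\tau^{-1}+1)\,\xi[v_\tau]=0.$$

In the equation for $u_{a,j}$ the terms involving $s_{aa'}$ cancel, and what remains is
$$\xi[w_{a,j}]=h(b_a)+\delta_{b_a}\big(x_0+j_1\xi[y_k]+j_2\xi[y_l]\big).$$
Consequently
$$\sum_jj_1\,\xi[w_{a,j}]=\delta_{b_a}\xi[y_l],\qquad\sum_jj_2\,\xi[w_{a,j}]=\delta_{b_a}\xi[y_k].$$
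With these values, the equation for $y_k$ reads $\sum_lT_{kl}\,\xi[y_l]=0$.

A solution thus consists of four independent choices: a class $h\in\Sel_2(A/K)$, a vector $(\xi[y_k])$ in the kernel of $T$, an element $x_0\in M^G$, and a vector $(\xi[v_\tau])$ satisfying the relation above. These determine all the other coordinates. Hence
$$\dim\Sel_2(A^d/K)=\dim\Sel_2(A/K)+\kappa(T)+\iota.\qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{periodic} and \ref{twoobs}}\label{proofs}

Let $\mathcal K$ be the set of values $\kappa(T)$ for admissible $T$. Block sums show that $\mathcal K$ is closed under addition. The next lemma rests on a standard fact from the model theory of modules \cite{Pre}: in a finite module, every subgroup stable under all endomorphisms is a projection of the solution set of a system of linear equations. We include the argument.

\begin{lemma}\label{gcd}
The subgroup $\langle\mathcal K\rangle$ of $\Z$ contains $\iota$ and $m(A)$.
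\end{lemma}

\begin{proof}
Let $P$ be a $p\times q$ operator matrix with adjoint $P^*$. Then $T_P=\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$ is admissible. Taking for $P$ the column $(\tau+1)_{\tau\in G}$ gives $\kappa(T_P)=\iota$. The zero matrix of size one gives $2g\in\mathcal K$.

Let $\tau\in G$ have odd order. The kernel of the admissible matrix
$$\begin{pmatrix}0&1&\tau\\1&0&1\\\tau^{-1}&1&0\end{pmatrix}$$
consists of the vectors $(x,\tau x,x)$ with $(\tau+\tau^{-1})x=0$. Hence $\dim M^\tau\in\mathcal K$.

It remains to treat the $\cE$-submodules of $\widetilde M=M\oplus M^*$. Let $k(P)$ be the dimension of the kernel of $P$ on $\widetilde M^q$. The transpose of $P^*:M^p\to M^q$ is $P:(M^*)^q\to(M^*)^p$. Therefore
$$\kappa(T_P)=k(P)+2g(p-q),$$
and $k(P)\in\langle\mathcal K\rangle$ for every $P$.

Choose a basis $n_1,\dots,n_{4g}$ of $\widetilde M$. We identify an $\F$-linear endomorphism $\alpha$ of $\widetilde M$ with the vector $(\alpha n_j)_j\in\widetilde M^{4g}$. Let $\rho$ be an element of $G$ or an operator $\delta_\sigma$, and write $\rho n_j=\sum_l\rho_{jl}n_l$ with $\rho_{jl}\in\F$. Then $\alpha$ commutes with $\rho$ if and only if
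$$\rho(\alpha n_j)=\sum_l\rho_{jl}\,(\alpha n_l)\qquad\text{for all }j.$$
So $\cE$ is the kernel of an operator matrix on $\widetilde M^{4g}$.

Now let $U$ be an $\cE$-submodule with basis $u_1,\dots,u_t$. Consider the following system in the unknowns $\alpha_1,\dots,\alpha_t$ and $x\in\widetilde M$:
$$\alpha_i\in\cE\quad(1\le i\le t),\qquad x=\sum_i\alpha_iu_i.$$
It is given by an operator matrix $P$, and its solution space projects onto $U$ by the coordinate $x$. Let $P'$ be obtained by adding the equation $x=0$. Then $\dim U=k(P)-k(P')\in\langle\mathcal K\rangle$.

All the numbers in Definition \ref{defm} lie in $\langle\mathcal K\rangle$, and hence so does $m(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
Replacing $A$ by a twist preserves $m(A)$ and changes conductors by bounded factors. So we may assume that $d_2(A)=r_0$.

An additive semigroup of non-negative integers contains all sufficiently large elements of the group that it generates. The semigroup $\mathcal K$ and the integer $\iota$ depend only on the group $G$, its action on $M$, and the subgroup $\delta(G_L)$ of $\End(M)$. For given $g$ there are finitely many such triples up to isomorphism. By Lemma \ref{gcd}, every multiple of $m(A)$ that is at least $C(g)$ therefore has the form $\kappa(T)+\iota$. Now apply Proposition \ref{raise}.
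\end{proof}

\begin{proof}[Proof of Theorem \ref{twoobs}]
The first assertion follows from Lemma \ref{lower}. For the second, choose a twist whose Selmer rank has parity $\epsilon$ and at which $t$ equals $t_\epsilon(A)$. Applying Proposition \ref{small} to it gives a twist of Selmer rank $r_0\le t_\epsilon(A)+C(g)$. By Theorem \ref{parity}, $r_0\equiv\epsilon\pmod2$. The assertion follows from Theorem \ref{periodic}, after enlarging $C(g)$.

We turn to the criteria for $m(A)=2$. A principal polarization identifies $M$ with $M^*$, compatibly with $G$ and with the $\delta_\sigma$. So $\cE$ is a ring of $2\times2$ matrices, and its modules have even dimension. The Weil pairing is nondegenerate on the fixed space of an element of odd order, so that space has even dimension too. Thus $m(A)$ is even, which settles case (iii).

In case (i), $\widetilde M^G$ is an $\cE$-submodule of dimension $2\dim A(K)[2]$. The greatest common divisor of this number and $2g$ is $2$.

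In case (ii), let $n$ be the order of the component group. A generator $\sigma$ of tame inertia acts on the 2-adic Tate module as $1+n\eta$, where $\eta$ has rank one and is nonzero modulo $2$. If $n$ is odd, then $\sigma-1$ has rank one on $M$. If $n\equiv2\pmod4$, then $\sigma\in G_L$ and $\delta_\sigma$ has rank one on $M$. In either case the kernel of this operator on $\widetilde M$ is an $\cE$-submodule of dimension $4g-2$, and $\gcd(2g,4g-2)=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Take $A'$ as in Theorem \ref{isogeny}. By Theorem \ref{periodic}, $N_r(A',X)\gg X/\log X$ for some $r$ bounded in terms of $g$. The twists $A^d$ and $A'^d$ are isogenous, so the rank of $A^d(K)$ is at most $d_2(A'^d)$.
\end{proof}

\end{document}
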